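\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title[Sub-ballisticity in a random potential]{The self-avoiding walk in a random potential is sub-ballistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

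\begin{abstract}
We study the self-avoiding walk on $\bbZ^d$, $d\ge2$, in an IID potential with finite exponential moments. We prove that at every temperature, for almost every environment and every $v>0$, the quenched probability that the walk of length $N$ reaches distance $vN$ is exponentially small. Without disorder this is the theorem of Duminil-Copin and Hammond. Their result does not transfer to the strong disorder phase, where the quenched connective constant is smaller than the annealed one, and by a theorem of Lacoin this phase contains every finite temperature in dimension two. Our proof folds a ballistic path repeatedly in lattice hyperplanes. It shows that a fold is almost free, and that the freedom to choose the hyperplane brings a gain comparable to the largest fluctuation of the free energy at that scale.
\end{abstract}
\maketitle

\section{Model and result}

\subsection{Introduction}

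A polymer chain in a frozen, impure medium is modelled by a self-avoiding walk whose weight depends on the sites that it visits. The basic question is how the impurities change the size of the chain.

Lacoin \cite{Lac} proved that in dimension two the impurities always lower the growth rate of the partition function below that of its mean, both on the percolation cluster and in a random potential. He read this as a sign that the trajectories localize and may be stretched, and he considered rigorous statements on their end-to-end distance to be out of reach. In this paper we prove such a statement for the walk in a random potential, in every dimension and at every temperature: disorder never stretches the walk to a positive speed.

\subsection{The homogeneous walk}

Let $\mathcal S_N$ be the set of self-avoiding paths of length $N$ on $\bbZ^d$ that start at $0$, and let $\mu_d=\lim|\mathcal S_N|^{1/N}$. A uniform element of $\mathcal S_N$ is diffusive when $d\ge5$ \cite{HS}. For every $d\ge2$, Duminil-Copin and Hammond \cite{DH} proved that it reaches distance $vN$ with exponentially small probability. Their theorem was recently made quantitative in \cite{APPP}.

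\subsection{The walk in a random potential}

We use the model of \cite[Section 5]{Lac}. Let $(\go_x)_{x\in\bbZ^d}$ be IID real variables with law $\bbP$, such that
\begin{equation}\label{mom}
\bbE\big[e^{\beta\go_0}\big]<\infty\quad\text{for all }\beta\in\bbR .
\end{equation}
For $S\in\mathcal S_N$ set
\[
\mathbf P_N^{\go}(S)=\frac1{Z_N}\exp\Big(\beta\sum_{n=0}^N\go_{S_n}\Big),
\]
where $Z_N$ is the normalizing constant.

\begin{proposition}\label{exist}
There is a constant $\mu=\mu(\beta)\in(0,\infty)$, the quenched connective constant, such that $Z_N^{1/N}\to\mu$ almost surely.
\end{proposition}

Jensen's inequality gives $\mu\le\mu_d\,\bbE[e^{\beta\go_0}]$. We speak of \emph{strong disorder} when this inequality is strict. For $d=2$ and non-constant $\go_0$, this happens for every $\beta\ne0$ \cite[Theorem 5.1]{Lac}.

\subsection{Main result}

\begin{theorem}\label{main}
Let $d\ge2$ and $\beta\in\bbR$, and assume \eqref{mom}. For every $v>0$ there is $c>0$ such that, almost surely, for all large $N$,
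\[
\mathbf P_N^\go\Big(\max_{n\le N}|S_n|\ge vN\Big)\le e^{-cN}.
\]
\end{theorem}

\begin{rem}\rm
The theorem covers Gaussian potentials and all bounded ones. It includes soft dilution, where sites have weight $1$ or $\delta>0$ in any proportion. It does not cover the percolation cluster itself, where $\delta=0$ (see Section \ref{open}).
\end{rem}

\subsection{Comparison with earlier work}

When the quenched and annealed constants coincide, Theorem \ref{main} follows from \cite{DH} and Markov's inequality. In strong disorder this argument fails for small $v$, because the annealed bound on the fast paths is then exponentially larger than $Z_N$. The proofs in \cite{DH,APPP} do not adapt either. They rest on Kesten's renewal structure and on rearrangements that preserve the weight of a path, and a quenched potential destroys both.

Le Doussal and Machta \cite{LDM} predicted that strong disorder produces a glassy phase, in which the chain follows an optimal path and may have a larger size exponent than the homogeneous walk. The rigorous results that we know of for the quenched walk on $\bbZ^d$ concern its partition function \cite{Lac,Lac2,CS}. Size exponents are known for some non-directed polymers without self-avoidance, in heavy-tailed potentials \cite{BTW}. To our knowledge, Theorem \ref{main} is the first sublinear bound on the size of the self-avoiding walk in strong disorder.

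\section{The quenched connective constant and two general inequalities}

\subsection{Notation and proof of Proposition \ref{exist}}

We replace $\go$ by $\beta\go$, so that $\beta=1$, and we call $\lambda$ the law of $\go_0$. All paths are self-avoiding, and may start anywhere. For $\gamma=(\gamma_0,\dots,\gamma_n)$ and a finite class $\cA$ of paths, set
\[
W(\gamma)=\prod_{t=0}^{n-1}\big(\mu^{-1}e^{\go(\gamma_t)}\big),\qquad X(\cA)=\log\sum_{\gamma\in\cA}W(\gamma).
\]
Until $\mu$ has been constructed, take $\mu=1$. Leaving out the last site makes $W$ multiplicative. It does not affect our statements, since $\max_{|x|\le N}|\go_x|=o(N)$ almost surely.

The function $X=X(\cA)$ is convex and non-decreasing in $\go$. Its derivative $p_x=\partial X/\partial\go_x$ is the Gibbs probability that the path uses $x$. We only consider sites with $p_x>0$.

Call a positive function $F$ of $\go$ \emph{tame} if $|\partial\log F/\partial\go_x|\le C$ for all $x$. The functions $e^X$ and $p_x$ are tame, with $C=1$. Sums and partial integrals preserve tameness with the same constant, and products and quotients add the constants. By \eqref{mom}, the integral of a tame function against $\lambda(d\go_x)$ is comparable to its value at $\go_x=0$.

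\begin{lemma}\label{conc}
If the paths of $\cA$ have length at most $n$, then $\bbE[e^{\theta(X-\bbE X)}]\le e^{C\theta^2n}$ for $|\theta|\le1$. Consequently, for $q\le e^{Cn}$ such classes,
\[
\bbE\Big[\max_{j\le q}|X(\cA_j)-\bbE X(\cA_j)|\Big]\le C\sqrt{n\log(2q)} .
\]
\end{lemma}

\begin{proof}
Let the index $x$ denote integration over $\go_x$ only. The derivative of $e^{\theta X}$ is $\theta p_xe^{\theta X}$, so tameness gives
\[
\mathrm{Ent}_x(e^{\theta X})\le \mathrm{Var}_x(e^{\theta X})/\bbE_x[e^{\theta X}]\le C\theta^2\,\bbE_x[p_x^2e^{\theta X}].
\]
Since $\sum_xp_x^2\le n$, tensorization and Herbst's argument \cite{BLM} conclude.
\end{proof}

Let $X_n(x)$ be the value of $X$ on all paths of length $n$ from $x$, and let $a_n=\bbE X_n(0)$. We have $X_{n+n'}(0)\le X_n(0)+\max_{|x|\le n}X_{n'}(x)$. Hence
\[
a_{n+n'}\le a_n+a_{n'}+C\sqrt{(n+n')\log(n+n')}.
\]
By the subadditive lemma of de Bruijn and Erd\H os \cite{dBE}, $a_n/n$ converges, and the limit is at least $\bbE\go_0$. Lemma \ref{conc} and the Borel--Cantelli lemma give Proposition \ref{exist}. \qed

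From now on $W$ is normalized with the true value of $\mu$, so that
\begin{equation}\label{norm}
\bbE X_n(0)=o(n),\qquad \max_{n\le N,\,|x|\le N}X_n(x)=o(N)\ \text{ in probability}.
\end{equation}

\subsection{The upper tail controls the lower one}

For Gaussian variables, the next lemma follows from Ehrhard's inequality, as in the work of Paouris and Valettas \cite{PV}. For a general law we use tameness instead, with a sequential coupling in the manner of Marton \cite{Marton}.

\begin{lemma}\label{ampli}
There is $C_*$, depending only on $\lambda$, with the following property. If $X=X(\cA)$, $\sigma\ge1$, $B\ge0$, and
\[
\bbP(X\ge y)\ge e^{-\sigma},\qquad \bbP(X>y+B)\le e^{-C_*\sigma},
\]
then $\bbP\big(X\ge y-C_*(B+\sigma)\big)\ge1/4$.
\end{lemma}

\begin{proof}
We may subtract $y$ from $X$ and assume that $\lambda$ is not a point mass. Enumerate the sites as $1,2,\dots$, and put $Z=e^X$. Let $\bbQ$ have density $\rho$ proportional to $Z/(1+Z)$. Then $\rho$ is tame, $\rho\le2e^\sigma$, and
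\begin{equation}\label{Qlow}
\bbQ(X\le-\sigma-t)\le2e^{-t}.
\end{equation}
Let $\rho_i$ be the $\lambda$-density of $\go_i$ given $\go_1,\dots,\go_{i-1}$ under $\bbQ$, and set
\[
\nu_i=\bbE_\bbQ\big[p_i/(1+Z)\,\big|\,\go_1,\dots,\go_{i-1}\big]\in(0,1].
\]
The function $\nu_i$ is tame. Since $\partial_i\log\rho=p_i/(1+Z)$, tameness gives
\[
c\nu_ie^{-C|v|}\le\rho_i'(v)\le C\nu_ie^{C|v|}.
\]
So $|\rho_i(v)-1|\le C\nu_ie^{C|v|}$, and the total variation distance between $\rho_i\lambda$ and $\lambda$ is at least $c\nu_i$. By Pinsker's inequality and the chain rule for relative entropy,
\begin{equation}\label{nusq}
\bbE_\bbQ\Big[\sum_i\nu_i^2\Big]\le C\sigma .
\end{equation}
Let $\go'$ have law $\bbQ$.

\smallskip\noindent\emph{Lowering $\go'$.}
Given $\go'$, independently for each $i$, keep $\go_i=\go_i'$ with probability $\min(1,1/\rho_i(\go'_i))$. Otherwise draw $\go_i$ from the law proportional to $(1-\rho_i)^+\lambda$, which has a bounded first moment. Then $\go$ has law $\bbP$. By convexity, $X(\go')-X(\go)\le\sum p_i(\go')|\go_i'-\go_i|$. Therefore, for a suitable $C'$,
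\begin{equation}\label{down}
\bbE\big[(X(\go')-X(\go))^+\,\big|\,\go'\big]\le C\Sigma(\go'),\qquad \Sigma=\sum_is_i,\quad s_i=p_i\nu_ie^{C'|\go_i|}.
\end{equation}
Let $\Sigma_0=C''(B+\sigma)$ with $C''$ large. If $\bbQ(\Sigma<\Sigma_0)\ge1/2$, then \eqref{Qlow}, \eqref{down} and Markov's inequality prove the lemma. Suppose therefore that $\bbQ(\Sigma\ge\Sigma_0)\ge1/2$.

\smallskip\noindent\emph{Raising $\go'$.}
The functions $\Sigma$ and $\rho s_i/\Sigma$ are tame. So for a large constant $b$,
\[
\sum_i\bbE_\bbQ\big[(s_i/\Sigma)\ind_{|\go_i|>b}\big]\le\tfrac14\sum_i\bbE_\bbQ[s_i/\Sigma]=\tfrac14 .
\]
We may also assume that $\lambda$ charges both $I=[-b,v_0]$ and $I'=[v_1,b]$ for some $v_0<v_1$. The terms with $|\go_i|\le b$ contribute at least $1/4$ to $\sum_i\bbE_\bbQ[(s_i/\Sigma)\ind_{\Sigma\ge\Sigma_0}]$. Resampling $\go_i$ in $I$ changes tame functions by bounded factors. Hence
\[
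\Sigma'=\sum_ip_i\nu_i\ind_{\go_i\in I}\quad\text{satisfies}\quad \bbE_\bbQ\big[(\Sigma'/\Sigma)\ind_{\Sigma\ge c\Sigma_0}\big]\ge c.
\]
As $\Sigma'\le\Sigma$, we get $\bbQ(\Sigma'\ge c\Sigma_0)\ge c$ for a smaller $c$.

Now, independently for each $i$ with $\go_i'\in I$, replace $\go'_i$ with probability $\nu_i$ by a sample of $\lambda(\cdot\,|I')$. Call the result $\go''$. By convexity, $X(\go'')-X(\go')$ is at least $v_1-v_0$ times the sum of $p_i(\go')$ over the replaced sites. Given $\go'$, this sum has mean $\Sigma'$ and variance at most $\Sigma'$. Together with \eqref{Qlow}, this shows that $X(\go'')>B$ with probability at least $c$, if $C''$ is large.

On the other hand, given the earlier coordinates of $\go'$ and $\go''$, the $\lambda$-density of $\go''_i$ is within $C\nu_i$ of $1$ in $L^2(\lambda)$. By \eqref{nusq}, the law of $\go''$ has relative entropy at most $C\sigma$ with respect to $\bbP$. The entropy inequality gives $\bbP(X>B)\ge e^{-C\sigma}$, a contradiction if $C_*$ is large.
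\end{proof}

\subsection{Folding an environment onto itself}

After a fold, two parts of a path that used to see independent environments see the same one. The next lemma bounds the resulting loss. Its convexity step is a discrete analogue of Kahane's inequality \cite{Kah}.

Let $\xi,\xi'$ be independent copies of an IID field on a finite set. For each $z$ in a finite set $\cY$, let $I_z$ and $O_z$ be disjoint sets of sites. Let $\psi_z(\xi,\xi')\in[0,1]$ be a non-decreasing function of $\xi|_{I_z}$ and $\xi'|_{O_z}$. Set
\[
T=\sum_{z\in\cY}\psi_z,\qquad D_{xz}=(I_x\cap O_z)\cup(O_x\cap I_z).
\]

\begin{lemma}\label{fold}
Suppose that each $I_z\cup O_z$ meets at most $\Delta\ge1$ distinct sets of the form $D_{xx'}$. If $\bbP(T(\xi,\xi')\ge1)\ge\pi$, then
\[
\bbP\big(T(\xi,\xi)\ge e^{-\sigma}\big)\ge e^{-\sigma},\qquad \sigma=\log(1/\pi)+C\sqrt{\log(2|\cY|)}\,\log(2\Delta).
\]
\end{lemma}

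\begin{proof}
Write $T=T(\xi,\xi')$, $\log\Gamma=\sqrt{\log(2|\cY|)}$ and $\pi_i=\bbP(T\ge\Gamma^i)$. Let $i$ be the first index with $\pi_{i+1}\le\pi_i/(8\Delta)$. Since $T\le|\cY|$, we have $i\le\log\Gamma$. Also $\pi_i\ge\pi(8\Delta)^{-i}$. Put $b=\Gamma^{i+1}$.

For a set $D$ of the form $D_{xx'}$, let $T^D$ be the value of $T$ after $\xi$ and $\xi'$ have been exchanged on $D$. The exchange is a measure-preserving involution, so
\[
\bbP(T<b,\ T^D\ge2b)=\bbP(T^D<b,\ T\ge2b).
\]
On the last event, the indices $z$ for which $I_z\cup O_z$ meets $D$ contribute more than $T/2$ to $T$. For a given configuration this can hold for at most $2\Delta$ sets $D$. So these probabilities sum to at most $2\Delta\pi_{i+1}$, and the event
\[
E=\{\Gamma^i\le T<b\ \text{ and }\ T^D<2b\text{ for all }D\}
\]
has probability at least $\pi_i/2$.

Fix $x\in\cY$. Modify $(\xi,\xi')$ by copying $\xi'$ into $\xi$ on $O_x$, and $\xi$ into $\xi'$ on $I_x$. Call $T_x$ the new value of $T$. This leaves $\psi_x$ unchanged, and it acts on $\psi_z$ exactly as the exchange on $D_{xz}$ does. Hence $T_x\le(2\Delta+1)b$ on $E$.

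The two modified fields coincide on $I_x\cup O_x$ and are independent elsewhere. We now identify them at the other sites, one at a time. As a function of the two variables at one site, $T$ has the form $\phi(\zeta)+\phi'(\zeta')$ with $\phi,\phi'$ non-decreasing, because $I_z\cap O_z=\emptyset$. For a convex function $\Phi$ and IID variables $\zeta,\zeta'$, symmetrization gives
\[
\bbE\,\Phi\big(\phi(\zeta)+\phi'(\zeta)\big)\ge\bbE\,\Phi\big(\phi(\zeta)+\phi'(\zeta')\big).
\]
Take $\Phi(t)=1/(1+t)$, multiply by $\psi_x$ and sum over $x$. We obtain
\[
\bbE\Big[\frac{T(\xi,\xi)}{1+T(\xi,\xi)}\Big]\ge\sum_x\bbE\Big[\frac{\psi_x(\xi,\xi')}{1+T_x}\Big]\ge\frac{\Gamma^i\,\bbP(E)}{4\Delta b}\ge\frac{\pi_i}{8\Delta\Gamma}\ge2e^{-\sigma}.
\]
The lemma follows, since $t/(1+t)\le e^{-\sigma}+\ind_{t\ge e^{-\sigma}}$.
\end{proof}

\section{Proof of the main result: consequences of a positive speed}

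\subsection{About the proof}

We argue by contradiction. If fast paths have the full growth rate, then the fastest of them are nearly straight. In \cite{DH}, such paths are bent at cone points, which gains entropy. We also bend them, using reflections as in \cite{HW}. With disorder, however, an entropy gain can be negligible next to the fluctuations of the free energy, whose order is unknown.

We therefore measure everything in one unit $U$, the largest value of $X$ typically found at a well-chosen scale $r$. The proof has three parts.
\begin{itemize}
\item Straight paths cost at most a constant times the unit of their own scale (Section \ref{sstraight}).
\item With a probability that is not too small, two given points of a hyperplane are joined, on one side of it, by paths that gain about $U$ (Sections \ref{sconn} and \ref{slink}). We call these paths \emph{links}.
\item Folding a straight path in a mirror costs $o(U)$. The region behind the mirror is then unused, so among many mirrors we can choose one with a good link behind it (Section \ref{sfold}).
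\end{itemize}
After $K$ folds the gain is of order $KU$. The scale $r$ is chosen so that this is impossible for large $K$.

\subsection{Reduction to straight paths}

Let $a_n(x)$ be the mean of $X$ on the paths of length $n$ from $0$ to $x$. By \eqref{norm} and Lemma \ref{conc}, $\max_xa_n(x)=o(n)$. Let $\cU$ be the set of limits of $x_n/n$ along subsequences on which $a_n(x_n)=o(n)$. This set is compact, non-empty and invariant under the symmetries of the lattice. By compactness, for each $\delta>0$ there is $c_\delta>0$ such that, for large $n$,
\begin{equation}\label{offU}
\mathrm{dist}(x/n,\cU)\ge\delta\quad\Longrightarrow\quad a_n(x)\le-c_\delta n .
\end{equation}

\begin{proposition}\label{key}
$\cU=\{0\}$.
\end{proposition}

This implies Theorem \ref{main}. Indeed, if $|x|\ge vN$ and $|x|\le n\le N$, the paths of $\mathcal S_N$ with $S_n=x$ have $\bbE X\le-c_vvN+o(N)$. There are polynomially many pairs $(n,x)$, so Lemma \ref{conc} and the Borel--Cantelli lemma conclude.

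From now on we suppose that Proposition \ref{key} fails, and we fix $u\in\cU$ of maximal Euclidean norm. Up to symmetry, one of the following holds.
\begin{itemize}
\item[(a)] The first two coordinates of $u$ are positive. We set $\ell(x)=x_1$ and $h(x)=x_2$, and $R$ changes the sign of $x_2$.
\item[(b)] $u$ is a positive multiple of $e_1$. We set $\ell(x)=\sum_jx_j$ and $h(x)=x_1-x_2$, and $R$ exchanges $x_1$ and $x_2$.
\end{itemize}
In both cases $\ell\circ R=\ell$ and $h\circ R=-h$. Both $\ell(u)$ and $h(u)$ are positive, and a step changes $\ell$ and $h$ by at most one. There are linearly independent images $v_1=u,v_2,\dots,v_d$ of $u$ under lattice symmetries, with $\ell(v_j)=\ell(u)$. We call $\ell$ the \emph{level} and $h$ the \emph{height}. Constants $C,c$ depend only on $d,\lambda,u$ unless we say otherwise, and we omit integer parts.

A \emph{bridge} is a path with $\ell(\gamma_0)\le\ell(\gamma_t)<\ell(\gamma_n)$ for $0\le t<n$. We allow $n=0$. A concatenation of bridges is a bridge, and the weights of its parts depend on disjoint slabs.

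Given $v\in\{v_1,\dots,v_d\}$, $\gep>0$ and $m$, call a time $t$ of a path $\gamma$ \emph{regular} if
\begin{equation}\label{reg}
|\gamma_{t'}-\gamma_t-(t'-t)v|\le\gep|t'-t|+m\quad\text{for all }t'.
\end{equation}

\begin{lemma}\label{lreg}
For each $\gep>0$ there is $m=m(\gep)\ge1$ with the following property. Let $\mathcal R_N$ be the class of paths of length $N$ from $0$ that have at most $\gep N$ irregular times. Along a subsequence, $X(\mathcal R_N)=o(N)$ in probability.
\end{lemma}

\begin{proof}
Take $x_N/N\to v$ with $a_N(x_N)=o(N)$. Cut the paths from $0$ to $x_N$ into blocks of $j$ steps, with average velocities $w_i$. Suppose that the endpoints of the blocks are prescribed, and that a fraction at least $\delta$ of the $w_i$ are at distance at least $\delta$ from $\cU$. By \eqref{offU}, the corresponding class has $\bbE X\le-\delta c_\delta N/2$ when $j$ is large. There are at most $e^{CN(\log j)/j}$ choices of endpoints. So by Lemma \ref{conc}, if $j$ is large, all these classes together have exponentially small weight with high probability.

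For the remaining paths, the mean of $|w_i|^2$ is at most $|v|^2+4\delta$, because $|v|$ is maximal. The mean of $w_i$ tends to $v$. Hence the mean of $|w_i-v|$ is at most $\sqrt{5\delta}$. By the maximal inequality, at most a fraction $2\sqrt{5\delta}/\gep$ of the blocks belong to some interval of blocks on which the mean of $|w_i-v|$ exceeds $\gep$. All times in the other blocks satisfy \eqref{reg} with $m=Cj$. It remains to take $\delta$ small.
\end{proof}

We always take $\gep\le\gep_0$, a small constant, and $m=m(\gep)$. If $t$ is regular, all visits to the level $\ell(\gamma_t)$ occur within $m_1=Cm$ steps of $t$. Earlier sites are below this level and later ones are above it. The same holds for the height when $v=u$.

Let $t<t'$ be regular times, at distance at least $2m_1$ from each other and from the ends of the path. The \emph{piece} between them runs from the last visit to the level $\ell(\gamma_t)$ to the first visit to the level $\ell(\gamma_{t'})$. It is a bridge.

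Cutting a path in this way discards portions of at most $Cm$ steps. Inside a box of side $Cn$, the paths of at most $Cm$ steps with a prescribed endpoint have total weight at most $e^J$, where $J=Cm(1+\max|\go_x|)$ and the maximum is over the box. By \eqref{mom},
\begin{equation}\label{junk}
\bbP(J>y)\le C_{A,m}\,n^de^{-Ay}\quad\text{for every }A>0.
\end{equation}

\subsection{The choice of scale}

Let $\Lambda_n=[0,n)^d\cap\bbZ^d$. Let $M_n$ be the value of $X$ on all bridges of length at most $n$ that start in $\Lambda_n$, and let $f(n)$ be a median of $M_n$. The bridges of length zero give $M_n\ge d\log n$.

The bridges with prescribed length and endpoints have $\bbE X\le0$. Otherwise, concatenating many translates of this class would contradict \eqref{norm}. By Lemma \ref{conc}, it follows that $f(n)\le C\sqrt{n\log n}$. So
\[
\chi=\limsup_{n\to\infty}\frac{\log f(n)}{\log n}\in[0,1/2].
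\]
We choose a sequence of pairs $(r,\alpha)$, with $r\to\infty$ and $0<\alpha\le3/5$, such that
\begin{equation}\label{peak}
f(n)\le U(n):=f(r)\max\big\{(n/r)^{\alpha},(n/r)^{\alpha/2}\big\}\quad\text{for all }n\ge2.
\end{equation}
This is the classical selection of P\'olya peaks.

\emph{Case I: $\chi>0$.} Fix $\alpha=6\chi/5$. The sequence $f(n)n^{-\alpha/2}$ is unbounded, so it has arbitrarily large record times $n'$. Let $r$ maximize $f(n)n^{-\alpha}$ over $n\ge n'$.

\emph{Case II: $\chi=0$.} Let $\alpha\to0$, and let $r$ maximize $f(n)n^{-\alpha}$ over $n\ge2$. Then $r\to\infty$, because $f$ is unbounded.

Set $k=1/\alpha$. From now on, constants do not depend on the pair $(r,\alpha)$. For $t\ge1$,
\begin{equation}\label{Uprop}
t^{\alpha/2}\le U(tn)/U(n)\le t^\alpha,\qquad U(n)\ge c(k+\log n).
\end{equation}
The last bound follows from $U(n)\ge d\log n$ and $U(1)\ge U(e^k)/e$.

The variable $M_{3jn}$ is at least the maximum of $j^d$ independent translates of $M_n$. Hence $\bbP(M_n>f(3jn))\le j^{-d}$, and so $\bbP(M_n>3t^\alpha U(n))\le t^{-d}$ for $t\ge1$. More generally, let $\cA$ be a class of bridges of length at most $Cn$ that start in a set of diameter at most $Cn$. Then
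\begin{equation}\label{tail}
\bbP\big(X(\cA)>C't^\alpha U(n)\big)\le t^{-d},\qquad t\ge1.
\end{equation}

\subsection{The cost of straight bridges}\label{sstraight}

Let $\cB^v_n$ be the class of bridges that start in $\Lambda_n$, have length in $[n/2,2n]$, and have at most $\sqrt\gep\,n$ irregular times.

\begin{proposition}\label{straight}
There are $C,c>0$, independent of $\gep$, such that for $n\ge n_0(\gep)$,
\[
\bbP\big(X(\cB_n^v)\ge-CU(n)\big)\ge c.
\]
\end{proposition}

We use Martin's bound for greedy lattice animals \cite{Martin}. If $(Y_z)_{z\in\bbZ^d}$ are IID and non-negative, then
\begin{equation}\label{animal}
\bbE\Big[\max_A\sum_{z\in A}Y_z\Big]\le Cq\int_0^\infty\bbP(Y_0>y)^{1/d}\,dy,
\end{equation}
where $A$ ranges over the connected sets of at most $q$ sites that contain $0$. Splitting $\bbZ^d$ into residue classes extends \eqref{animal} to stationary fields with a bounded range of dependence.

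\begin{proof}
Let $\gamma\in\mathcal R_N$, with $N\gg n$. Let $t_0$ be its first regular time after $2m_1$. Let $t_{i+1}$ be the first regular time at or after $t_i+n$, and stop before $N-2m_1$. The piece between $t_i$ and $t_{i+1}$ has \emph{rank} $j$ if $2^jn\le t_{i+1}-t_i<2^{j+1}n$. It is \emph{nice} if it has rank $0$ and $[t_i,t_{i+1}]$ contains at most $\sqrt\gep\,n$ irregular times.

In an interval of positive rank, at least half of the times are irregular. The two leftover ends of $\gamma$ have total length at most $\gep N+Cn$. Since $\gep$ is small, there are at least $N/(4n)$ nice pieces.

Sort the paths by recording, for each piece, its rank, whether it is nice, and the cube $nz+\Lambda_n$ in which it starts. After a piece of rank $j$ there are at most $C2^{jd}$ choices for the next cube. So the number of records is at most $e^{CN/n+o(N)}$.

For a fixed record, $X$ is at most the sum of the following terms. Here $H$ is a large constant.
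\begin{itemize}
\item The two ends contribute $o(N)$, by \eqref{norm}.
\item Each cut contributes a translate of $J$.
\item A piece of rank $j$ that is not nice contributes a translate of $M_{2^{j+1}n}$, attached to the cube of side $2^jn$ in which it starts.
\item A nice piece starting in $nz+\Lambda_n$ contributes $X(\cB^v_n+nz)$. This is at most a translate of $M_{2n}$ plus $HU(n)(\ind_{E_z}-1)$, where $E_z=\{X(\cB^v_n+nz)\ge-HU(n)\}$.
\end{itemize}
The levels $\ell(\gamma_{t_i})$ increase, and they do so by at least $c2^jn$ across a piece of rank $j$. So each cube of side $2^jn$ is used by at most $C$ pieces of rank $j$. The cubes of this side visited by $\gamma$ form a connected set of size at most $CN/(2^jn)$.

We apply \eqref{animal} at each rank. By \eqref{tail}, the translates of $M$ contribute in expectation at most
\[
\sum_{j\ge0}C\frac{N}{2^jn}\,U(2^jn)\le C\frac Nn\,U(n).
\]
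By \eqref{junk}, the same bound holds for the cuts when $n\ge n_0(\gep)$. The indicators sum to at most $C(N/n)\bbP(E_0)^{1/d}$ in expectation. By Markov's inequality, with probability at least $1/2$,
\[
X(\mathcal R_N)\le o(N)+\frac Nn\,U(n)\Big(C-\frac H4+CH\,\bbP(E_0)^{1/d}\Big).
\]
Lemma \ref{lreg} forces the bracket to be non-negative. Taking $H=8C$ gives $\bbP(E_0)\ge c$.
\end{proof}

\subsection{Joining two given points}\label{sconn}

In this subsection and the next we fix small constants $\theta$, $\kappa$, $\gep$, $\delta_0$, and then a large constant $s_0$. They are chosen in this order, each in terms of the previous ones. In particular $m$ is a constant here. Set $C_0=16(d+2)$ and
\[
v_*=2u+\theta\sum_{j=1}^dv_j,\qquad B_s=\{b\in\bbZ^d:|b-sv_*|\le\kappa s\}\quad(s\ge s_0).
\]
For $b\in B_s$, let $\cK_s(b)$ be the class of bridges from $0$ to $b$ that have length at most $C_0s$ and whose heights stay in $[0,h(b)]$. We call these bridges, and their translates, \emph{connections}. Let $D(s)\ge0$ be minimal such that
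\[
\bbP\big(X(\cK_s(b))\ge-D(s)\big)\ge1/4\quad\text{for all }b\in B_s .
\]
A shortest lattice path with suitably ordered steps is a connection, so $D(s)\le Cs$.

\begin{lemma}\label{pin}
Let $\cT$ be a class of bridges from a set $Q$ to a set $Q'$. Let $x_0,x_0'$ be such that $Q-x_0\subset B_s$ and $x_0'-Q'\subset B_s$. Let $\widehat\cT$ be the class of bridges from $x_0$ to $x_0'$ obtained by attaching a connection of scale $s$ at each end. Then
\[
\bbP\big(X(\widehat\cT)\ge y-2D(s)-C\log s\big)\ge\tfrac1{16}\,\bbP(X(\cT)\ge y).
\]
\end{lemma}

\begin{proof}
If $X(\cT)\ge y$, then for some $(x,x')$ the bridges of $\cT$ from $x$ to $x'$ have $X\ge y-C\log s$. Choose such a pair with $\ell(x')$ minimal, breaking ties by a fixed order. The event that a given pair is chosen depends only on the levels below $\ell(x')$. So, conditionally on it, the connections from $x'$ to $x_0'$ have $X\ge-D(s)$ with probability at least $1/4$.

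Next, among the points $x\in Q$ from which the extended bridges have $X\ge y-D(s)-C\log s$, choose one with $\ell(x)$ maximal. This choice depends only on the levels at or above $\ell(x)$. Attach the connections from $x_0$ to $x$ in the same way.
\end{proof}

\begin{proposition}\label{conn}
There is $C_1$ such that $D(s)\le C_1U(s)$ for all $s\ge s_0$.
\end{proposition}

\begin{proof}
For $s\le s_0/\delta_0$ this follows from $D(s)\le Cs$. Let $s>s_0/\delta_0$. Set $s'=\max(s_0,se^{-Ak})$, where $A$ is large enough to ensure $s'\le\delta_0s$. We prove that
\begin{equation}\label{rec}
D(s)\le C_AU(s)+CD(s'),
\end{equation}
with $C$ independent of $A$. Either $s'=s_0$ or $U(s')\le e^{-A/2}U(s)$. So for large $A$, \eqref{rec} gives the proposition by induction.

\smallskip\noindent\emph{Step 1: cheap pairs of cells.}
Cut $\bbZ^d$ into cubic \emph{cells} of side $c\kappa s'$ and diameter at most $\kappa s'/2$. The number $\mathcal N$ of pairs of cells within distance $Cs$ of the origin satisfies $\log\mathcal N\le\min(C_Ak,C\log s)$.

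Fix $v\in\{v_1,\dots,v_d\}$. Let $\cT^v(Q,Q')$ be the class of bridges from the cell $Q$ to the cell $Q'$, of length at most $8s$, whose first and last times satisfy \eqref{reg} with $Cm$ in place of $m$. Every piece of a path of $\cB^v_{4s}$ belongs to one of these classes. With $c$ from Proposition \ref{straight} and $H$ a large constant, call $(Q,Q')$ \emph{cheap} if
\[
\bbP\big(X(\cT^v(Q,Q'))\ge-HU(s)\big)\ge c/(4\mathcal N).
\]
We claim that some $\gamma\in\cB^v_{4s}$ has all its pieces joining cheap pairs.

By Proposition \ref{straight}, \eqref{junk} and \eqref{tail}, the following hold together with positive probability:
\begin{itemize}
\item $X(\cB^v_{4s})\ge-CU(s)$ and $J\le U(s)$;
\item the bridges of length at most $8s$ that start within distance $Cs$ of the origin have $X\le CU(s)$;
\item every pair that is not cheap has $X(\cT^v(Q,Q'))<-HU(s)$.
\end{itemize}
A path of $\cB^v_{4s}$ consists of any given one of its pieces, two discarded portions and two further bridges. If the claim were false, we would get $X(\cB^v_{4s})\le\log\mathcal N+(C-H)U(s)$ on this event, which is impossible for large $H$.

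Let $\gamma^j$ be the deterministic path that the claim provides for $v=v_j$.

\smallskip\noindent\emph{Step 2: reaching a given target.}
Let $|b'-\theta s\sum v_j|\le2\kappa s$. We find one piece of each $\gamma^j$, of length at most $3\theta s$, such that the displacements of these pieces sum to $b'+O(m)$.

Define $g_j:\bbR\to\bbR^d$ coordinatewise as the minimum of $\gamma^j_{t'}-t'v_j+\gep|t-t'|$ over the regular times $t'$. The function $g_j$ is $C\gep$-Lipschitz. By \eqref{reg}, it equals $\gamma^j_t-tv_j+O(m)$ at each regular time $t$. The map
\[
\Psi(t_1,\dots,t_d)=\sum_j\big(t_jv_j+g_j(t_j)\big)
\]
is a small Lipschitz perturbation of an invertible linear map. So it is a bi-Lipschitz bijection of $\bbR^d$, and so is $\Theta(\mathbf t)=\Psi^{-1}(\Psi(\mathbf t)+b')$. Each coordinate of $\Theta(\mathbf t)-\mathbf t$ is $\theta s+O((\kappa+\gep)s)$, and so lies in $[\theta s/2,2\theta s]$.

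Consider the points $\mathbf t\in[s/2,s]^d$ for which, for some $j$, the time $\lfloor t_j\rfloor$ or $\lfloor\Theta(\mathbf t)_j\rfloor$ is irregular for $\gamma^j$. They form a set of measure at most $C\sqrt\gep\,s^d$. Any other point of the cube gives the required pieces.

\smallskip\noindent\emph{Step 3: assembling.}
Let $b\in B_s$. Take a piece of $\gamma^1$ with displacement $z_0=su+O(\sqrt\gep\,s)$. Apply Step 2 to $b'=b-2z_0-2(d+2)s'v_*$. We use $d+2$ pieces, in this order: the long piece, the $d$ short ones, and the long piece again.

Apply Lemma \ref{pin} at scale $s'$ to the class $\cT^v(Q,Q')$ of each of these pieces. Place $x_0$ and $x_0'$ at distance about $s'v_*$ from the ends of the piece. Since $\kappa s'\gg m$, we can adjust these points so that the $d+2$ displacements $x_0'-x_0$ sum exactly to $b$. Concatenate translates of the resulting classes.

The paths obtained belong to $\cK_s(b)$. Their length is at most $(d+2)(8s+2C_0s')\le C_0s$. The first connection gains height $cs'$, and the long bridge that follows leaves the range of heights of its endpoints by at most $Cm$. The symmetric statement holds at the other end. The middle part stays within distance $C(\theta+\kappa+\delta_0)s$ of $su$, while $h(b)$ is close to $2sh(u)$.

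The $d+2$ classes lie in disjoint slabs. Therefore
\[
\bbP\big(X(\cK_s(b))\ge-CU(s)-2(d+2)D(s')\big)\ge e^{-C_Ak}.
\]
By \eqref{tail} with $t=e^{C_*C_Ak}$, we also have $\bbP(X(\cK_s(b))>C_A'U(s))\le e^{-C_*C_Ak}$. Lemma \ref{ampli} and the bound $k\le CU(s)$ now give \eqref{rec}.
\end{proof}

\subsection{Links}\label{slink}

Write $U=U(r)=f(r)$. For $b$ with $h(b)=-1$, a \emph{link} from $0$ to $b$ is a path of length at most $C_2r$ all of whose sites but the last have $h\ge0$. Let $\mathcal L(b)$ be the class of these links.

\begin{proposition}\label{link}
There is $C_2$ with the following property. For all large $r$ there is $b_*\in\bbZ^d$, with $h(b_*)=0$, $\ell(b_*)\ge10r\,\ell(u)$ and $|b_*|\le C_2r$, such that
\[
\bbP\big(X(\mathcal L(b))\ge U-C_2k\big)\ge e^{-C_2k}\quad\text{whenever }h(b)=-1,\ |b-b_*|\le r.
\]
\end{proposition}

\begin{proof}
Let $r'=\max(s_0,re^{-Ak})$. By Proposition \ref{conn} and \eqref{Uprop}, we can fix $A$ so that the loss $2D(r')+C\log r'$ in Lemma \ref{pin} is at most $U/2$ for large $r$.

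We have $M_r\ge U$ with probability at least $1/2$. Sort the bridges counted in $M_r$ by the cells of scale $r'$ that contain their endpoints. One of the at most $e^{Ck}$ resulting classes has $X\ge U-Ck$ with probability at least $e^{-Ck}$. Lemma \ref{pin} turns it into a class $\widehat\cT$ of bridges with fixed endpoints and length at most $3C_0r$, such that
\[
\bbP\big(X(\widehat\cT)\ge U/2-Ck\big)\ge e^{-Ck}.
\]

Let $s=C'jr$, with $C'$ a large constant and $j$ an integer. Let $b_1$ be a lattice point nearest to $sv_*$, and set $b_*=b_1+Rb_1$. Concatenate the following, in this order:
\begin{itemize}
\item a connection from $0$ to $b_1$;
\item $j$ translates of $\widehat\cT$;
\item the image under $R$ of a connection of scale $s$, ending at a neighbour of $b$ of height $0$;
\item one step to $b$.
\end{itemize}
If $C'$ is large, the displacement required of the third part lies in $RB_s$, and the second part stays at positive heights. So these paths are links, for a suitable $C_2$. The weights of the parts are independent. With probability at least $e^{-Cjk}$, the total value of $X$ is at least
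\[
jU/2-Cjk-2C_1(C'j)^{3/5}U-C .
\]
It suffices to fix $j$ large.
\end{proof}

\section{Folding: end of the proof}\label{sfold}

\subsection{Reduction to a single fold}

Use the coordinates $\tau=\ell/\ell(u)$ and $\eta=h/h(u)$. Let $K$ be a large integer, and let $C_3$ be a large constant. We now take $\gep=K^{-5}$ and $m=m(\gep)$, and we set
\[
n_1=\lceil e^{C_2k}\rceil,\qquad n_2=\lceil e^{C_2k}\log K\rceil,\qquad L=C_3n_1n_2r,\qquad N_0=40KL .
\]
Set $w=r/4$ in Case I and $w=L/10$ in Case II. In Case I, the choice of $K$ may depend on the fixed value of $\alpha$. The notation $o(\cdot)$ and $O(\cdot)$ for functions of $r$ refers to $r\to\infty$ with $K$ fixed. By \eqref{Uprop},
\begin{equation}\label{UN}
U(N_0)\le C(K\log K)^\alpha\,U .
\end{equation}

Every path of $\cB^u_{N_0}$ has a regular time. So it stays within distance $C\gep N_0$ of a uniform motion with velocity $u$, and this distance is much smaller than $w$ when $K$ is large. Sort these paths into $CN_0/w$ classes according to the values of $\tau$ and $\tau-\eta$ at their starting point. By Proposition \ref{straight}, a translate $\cB$ of one of these classes has the following properties.
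\begin{itemize}
\item Its paths start at $\tau\le0$ and end at $\tau\ge10KL$.
\item They stay in the strip $|\tau-\eta|\le w$, and $\tau$ never decreases along them by more than $w$.
\item $\bbP\big(X(\cB)\ge-CU(N_0)\big)\ge\pi_0:=cw/N_0$.
\end{itemize}

For $0\le i\le K$, let $\cC_i$ be the class of bridges $\gamma$ of length at most $2N_0+(K-i)L$ for which there is $\tilde\gamma\in\cB$ with the two properties below.
\begin{itemize}
\item $\gamma$ coincides with $\tilde\gamma$ up to the first time $t_*$ at which $\tau(\tilde\gamma_{t_*})\ge10iL$.
\item $\tau(\gamma_t)\ge(10i-1)L$ for all $t\ge t_*$.
\end{itemize}
Note that $\cB\subset\cC_K$.

\begin{proposition}\label{onefold}
Let $1\le i\le K$, $y=y(r)$ and $\pi=\bbP(X(\cC_i)\ge y)$. Assume that $\log(1/\pi)$ is $O(1)$ in Case I and $o(k)$ in Case II. Then for large $r$,
\[
\bbP\big(X(\cC_{i-1})\ge y+U/2\big)\ge
\begin{cases}(1-4/K)\,\pi&\text{in Case I},\\ e^{-o(k)}\,\pi&\text{in Case II}.\end{cases}
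\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{key}]
Apply Proposition \ref{onefold} $K$ times, starting from $\cB$. For large $K$, \eqref{UN} shows that
\[
X(\cC_0)\ge KU/2-CU(N_0)\ge KU/3
\]
with probability at least $e^{-5}\pi_0$ in Case I, and at least $e^{-o(k)}$ in Case II. We compare this with \eqref{tail} at scale $N_0$.

In Case I we have $\pi_0\ge c_\alpha/(K\log K)$. Take $t=C_\alpha(K\log K)^{1/2}$, so that $t^{-d}<e^{-5}\pi_0$. Since $3\alpha/2\le9/10$, we obtain $K\le C_\alpha'(K\log K)^{9/10}$.

In Case II take $t=e^k$. For large $r$ we obtain $K\le C(K\log K)^{3/5}$.

Both inequalities are false for large $K$.
\end{proof}

\subsection{Proof of Proposition \ref{onefold}}

The assumption on $\pi$ gives $\log(1/\pi)=o(U)$ in both cases. For each $\gamma\in\cC_i$, fix one path $\tilde\gamma$ as in the definition of $\cC_i$.

\smallskip\noindent\emph{Step 1: choosing the mirrors.}
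Consider the heights $a$ with $a/h(u)\in[(10i-5)L,(10i-4)L]$. Each $\tilde\gamma$ visits all of them before time $t_*$. Say that $a$ is \emph{good} for $\gamma$ if $\tilde\gamma$ has a regular time at height $a$. For each $\gamma$, the fraction of these heights that are not good is at most $CK\sqrt\gep\le1/(4K)$.

Let $q_a$ be the Gibbs probability, within $\cC_i$, that $a$ is not good. At least half of the heights satisfy $\bbE[q_a;\,X(\cC_i)\ge y]\le\pi/(2K)$. If $C_3$ is large, we can choose $n_1n_2$ of these heights at mutual distances larger than $C_2r$. We call them \emph{mirrors}. For a mirror $a$, let $\cC_i^a\subset\cC_i$ be the class of paths for which $a$ is good. Markov's inequality gives
\begin{equation}\label{step1}
\bbP\big(X(\cC_i^a)\ge y-\log2\big)\ge(1-1/K)\pi .
\end{equation}

\smallskip\noindent\emph{Step 2: cutting at a mirror.}
For $\gamma\in\cC_i^a$, let $t^-$ and $t^+$ be its first and last visits to height $a$ before $t_*$. Both are within $m_1$ steps of a regular time of $\tilde\gamma$. Let $\gamma^{\rm in}$ be the part of $\gamma$ up to time $t^-$, and let $\gamma^{\rm out}$ be the part from time $t^++1$ on. Let $\mathcal P_a$ be the set of pairs $(\gamma^{\rm in},\gamma^{\rm out})$ that arise in this way, and set
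\[
X_a'=\log\sum_{\mathcal P_a}W(\gamma^{\rm in})W(\gamma^{\rm out})\ \ge\ X(\cC_i^a)-J .
\]
Since $\log N_0=O(k+\log r)=O(U)$, the bounds \eqref{junk} and \eqref{step1} give
\begin{equation}\label{step2}
\bbP\big(X_a'\ge y'\big)\ge(1-2/K)\pi,\qquad\text{for some } y'=y-o(U).
\end{equation}

Let $\varrho$ be the lattice reflection, with linear part $R$, that fixes $\{h=a\}$, followed by the translation by $b_*$. For two fields $\xi,\xi'$, set
\[
Z_a(\xi,\xi')=\sum_{\mathcal P_a}W_\xi(\gamma^{\rm in})\,W_{\xi'}(\varrho\gamma^{\rm out}),\qquad X_a=\log Z_a(\go,\go).
\]
The weights of the incoming parts use only sites of $\{h<a,\ \tau\le(10i-2)L\}$. Those of the outgoing parts use only sites outside this set. Hence $X_a'$ has the law of $\log Z_a(\xi,\xi')$ for independent copies $\xi,\xi'$ of $\go$. Moreover, $X_a$ does not depend on the environment in
\[
H_a=\{h\ge a,\ \tau\le(10i-2)L\}.
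\]

\smallskip\noindent\emph{Step 3: the cost of the fold.}
We show that, uniformly over the mirrors, for some $y_1=y-o(U)$,
\begin{equation}\label{step3}
\bbP(X_a\ge y_1)\ge\pi_1:=
\begin{cases}(1-2/K)\,\pi&\text{in Case I},\\ e^{-o(k)}\,\pi&\text{in Case II}.\end{cases}
\end{equation}
Sort the pairs by the point $z$ of the grid $a/h(u)-r/2+r\bbZ$ such that $z\le\tau(\gamma_{t^-})<z+r$. Let $\cY$ be the set of values of $z$ that occur, and write $Z_a=\sum_{z\in\cY}Z_{a,z}$. Since $\tilde\gamma$ stays in the strip, $|\cY|=1$ in Case I and $|\cY|\le L/r$ in Case II.

Let $\delta=(a-h)/h(u)$ denote the depth below the mirror. By \eqref{reg}, for large $r$, the weighted sites of $\gamma^{\rm in}$ lie in the wedge
\[
\{\delta>0,\ |\tau-z+\delta|\le\delta/10+2r\}.
\]
The sites of $\varrho\gamma^{\rm out}$ lie in the wedge
\[
\{\delta>0,\ |\tau-z-\tau(b_*)-\delta|\le\delta/10+2r\}
\]
or in the far region $F=\{\tau\ge(10i-1)L\}$.

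Cut $\{\delta>0\}$ into layers. Layer $0$ is $\{\delta\le r\}$, and layer $j\ge1$ is $\{2^{j-1}r<\delta\le2^jr\}$. Cut layer $j$ into \emph{tiles} of width $2^jr/20$ in the coordinate $\tau$. Let $I_z$ be the union of the tiles that meet the first wedge. Let $O_z$ be the union of $F$ and the tiles that meet the second wedge. We intersect all these sets with a large box that contains all the paths. Then
\begin{align*}
I_z&\subset\{-3\delta-4r\le\tau-z\le-\delta/3+4r\},\\
O_z\setminus F&\subset\{\delta/3-4r\le\tau-z-\tau(b_*)\le3\delta+4r\}.
\end{align*}
No $I_z$ meets $F$, and $I_z\cap O_z=\emptyset$ because $\tau(b_*)\ge10r$. In Case I it follows that $X_a$ and $X_a'$ have the same law, and \eqref{step3} follows from \eqref{step2}.

In Case II, a point of $I_z\cap O_x$ satisfies
\[
2\delta/3-8r\le z-x-\tau(b_*)\le6\delta+8r .
\]
So its depth is such that $\delta+r$ is comparable to $|x-z|+r$. Thus each set $D_{xz}$ of Lemma \ref{fold} is a union of tiles from a bounded number of consecutive layers, with index at most $C\log(L/r)$. If $D_{xx'}$ meets $I_z\cup O_z$ in layer $j$, all its tiles lie within $\tau$-distance $C2^jr$ of $z$. Given $z$ and $j$, this leaves a bounded number of possible sets. So the hypothesis of Lemma \ref{fold} holds with $\Delta=C\log(L/r)=O(k)$.

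Apply that lemma to $\psi_z=\min(1,e^{-y'}Z_{a,z})$. Since $\log|\cY|=O(k)$, it gives
\[
\sigma=\log(1/\pi)+O(\sqrt k\log k)=o(k)=o(U).
\]
This proves \eqref{step3}.

\smallskip\noindent\emph{Step 4: closing the gap with a link.}
Take a pair in $\mathcal P_a$. The first site of $\varrho\gamma^{\rm out}$ differs from the last site of $\gamma^{\rm in}$ by a vector $b$ with $h(b)=-1$ and $|b-b_*|\le Cm\le r$. Join these two sites by a translate of a link of $\mathcal L(b)$. All sites of this link but the last lie in $H_a$, and outside $H_{a'}$ for every higher mirror $a'$.

The resulting path is self-avoiding. Indeed, $\gamma^{\rm in}$ and $\varrho\gamma^{\rm out}$ are separated in level by the shift $b_*$, and they avoid $H_a$, apart from the last site of $\gamma^{\rm in}$.

The path also belongs to $\cC_{i-1}$. It follows $\tilde\gamma$ up to time $t^-$, and it stays in $\{\tau\ge(10i-6)L\}$ afterwards. Its length has grown by at most $C_2r\le L$. It is still a bridge, because $\varrho$ only shifts levels and the link lies well between the initial and final levels.

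The path determines $a$, through its maximal height in $\{\tau\le(10i-2)L\}$. It then determines the pair and the link.

For each mirror $a$, sample a pair from $\mathcal P_a$ with probability proportional to $W(\gamma^{\rm in})W(\varrho\gamma^{\rm out})$, independently given $\go$. Let $Y_a$ be the value of $X$ on the links that close the gap of this pair. We have shown that
\begin{equation}\label{sumlinks}
e^{X(\cC_{i-1})}\ge\sum_a\bbE\big[e^{X_a+Y_a}\,\big|\,\go\big].
\end{equation}

\smallskip\noindent\emph{Step 5: finding good links.}
We reveal the mirrors in increasing order. Let $\mathcal G_a$ be generated by the environment outside $H_a$, the pairs sampled at the mirrors up to $a$, and the marks, defined next, of the mirrors below $a$. The environment in $H_a$ is independent of $\mathcal G_a$. So by Proposition \ref{link},
\[
\bbP\big(Y_a\ge U-C_2k\,\big|\,\mathcal G_a\big)\ge e^{-C_2k}.
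\]
Using additional randomness, we \emph{mark} $a$ on a part of this event that has conditional probability exactly $e^{-C_2k}$. The mark of $a$ is measurable with respect to $\mathcal G_{a'}$ for $a'>a$. Therefore the marks of the mirrors $a'\ge a$ are IID and independent of $\mathcal G_a$. In particular, they are independent of $X_a$.

Split the mirrors into $n_1$ groups of size $n_2$. For a group $g$, let $G_g$ be the event that it contains a marked mirror, and that its \emph{highest} marked mirror $a$ has $X_a\ge y_1$. Whether $a$ is the highest marked mirror of its group depends only on the marks of the mirrors $a'\ge a$. Hence, by \eqref{step3},
\[
\bbP(G_g)\ge\big(1-(1-e^{-C_2k})^{n_2}\big)\,\pi_1\ge(1-1/K)\,\pi_1 .
\]
Let $\Xi=n_1^{-1}\sum_g\bbP(G_g\,|\,\go)$. Since $n_1\ge e^{C_2k}$, \eqref{sumlinks} gives
\[
X(\cC_{i-1})\ge y_1+U+\log\Xi .
\]
The variable $\Xi$ lies in $[0,1]$ and has mean at least $(1-1/K)\pi_1$. So $\Xi\ge\pi_1/K$ with probability at least $(1-2/K)\pi_1$. On this event,
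\[
X(\cC_{i-1})\ge y_1+U-\log(K/\pi_1)=y+U-o(U).
\]
This proves Proposition \ref{onefold}, and with it Theorem \ref{main}. \qed

\section{What the method leaves open}\label{open}

The proof never uses that the potential is non-constant. So it also gives a proof of the theorem of \cite{DH} that avoids Kesten's relation for irreducible bridges. Like the original proof it argues by contradiction, and it gives no rate. We expect the quenched walk to have size at most $N^{\nu}$ for some $\nu<1$, but we cannot prove this.

The corresponding statement on the supercritical percolation cluster also remains open in strong disorder. Lemmas \ref{conc} and \ref{ampli} rely on the fact that changing one variable has a controlled effect on the partition function. To close an edge, one would need to reroute a possibly dense self-avoiding path inside the cluster, and we do not know how to do this at a bounded cost.

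\end{document}
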